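\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate,url}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\setc}{\textsc{Set Cover}}
\newcommand{\domset}{\textsc{Dominating Set}}
\newcommand{\tsat}{\textsc{3SAT}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\title{Set Cover Without the Projection Games Conjecture:\\ An Optimal Time-Approximation Tradeoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cygan, Kowalik, and Wykurz [IPL 2009] showed that \setc\ on $n$ items can be approximated within $\ln(n/d)+O(1)$ in time exponential in $d$, and Chlamt\'a\v{c}, Friggstad, and Georgiou reached the same ratio with $d$ levels of the Lov\'asz--Schrijver hierarchy. For instances with polynomially many sets, this tradeoff was known to be optimal only under Moshkovitz's Projection Games Conjecture.

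We prove that it is optimal without the conjecture, along nearly the whole curve. Suppose that \tsat\ requires time $2^{N^{1-o(1)}}$, which is a weaker assumption than the Exponential Time Hypothesis. Then for $d\ge \exp((\ln\ln n)^{C})$, the best ratio achievable in time $2^d\poly(n)$ is $\ln n-(1\pm o(1))\ln d$, even with unit costs and at most $n$ sets. The same holds for \domset\ on $n$ vertices. In particular, ratio $(1-\gamma)\ln n$ takes time $2^{n^{\gamma\pm o(1)}}$.

Known reductions with gap $r$ start from a projection game with soundness error about $1/r^2$, and this is where the conjecture is used. We give a reduction which tolerates a far larger error, provided that the same error bound holds against lists of $\poly(r)$ answers. We then construct such games with almost linear size and short labels.
\end{abstract}

\section{Introduction}

In the \setc\ problem we are given $n$ items and $m$ subsets of the items, called cover-sets, and we look for the smallest collection of cover-sets that contains every item. We write $\OPT$ for the size of this collection. The problem appears on Karp's list of NP-complete problems~\cite{karp}, and it has been a test case for approximation algorithms ever since. All of our results are lower bounds for unit costs, so they apply to the weighted problem as well.

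Johnson~\cite{johnson}, Lov\'asz~\cite{lovasz}, and Chv\'atal~\cite{chvatal} proved that the greedy algorithm has ratio $H_n=\ln n+O(1)$, and Slav\'ik~\cite{slavik} sharpened this to $\ln n-\ln\ln n+O(1)$ for unit costs. With more time one can do better. Cygan, Kowalik, and Wykurz~\cite{CKW} obtained ratio $1+\ln(n/d)$ in time $2^{d}\poly(n,m)$ for unit costs. Chlamt\'a\v{c}, Friggstad, and Georgiou~\cite{CFG} gave a simpler algorithm with ratio $H_{n/d}$ and running time $m^{O(d)}\poly(n,m)$ for every $1\le d\le n$. They showed that level $d$ of the Lov\'asz--Schrijver hierarchy achieves the same ratio once the objective function is lifted. They also pointed out that the tradeoff is essentially optimal if both the Projection Games Conjecture and the Exponential Time Hypothesis (ETH)~\cite{IP} hold.

On the hardness side, Lund and Yannakakis~\cite{LY} proved the first logarithmic lower bound. Feige~\cite{feige} ruled out ratio $(1-\gamma)\ln n$ unless NP has slightly superpolynomial algorithms. Moshkovitz~\cite{moshkovitz} and Dinur and Steurer~\cite{DS} showed that this ratio is NP-hard. Their reduction has a large polynomial blowup, so under ETH it excludes only time $2^{n^{c\gamma}}$ for a small constant $c$. Bonnet, Lampis, and Paschos~\cite{BLP} noted that it was open whether $c$ can be taken close to~$1$. Cygan, Halld\'orsson, and Kortsarz~\cite{CHK} obtained the exponent $n^{\gamma-\eps}$ for every constant $\gamma$, using instances with a \emph{quasi-polynomial} number of cover-sets. Such instances do not give the tight bound when $m$ is polynomial in $n$, or for a graph problem such as \domset. To reach the tight exponent with polynomially many cover-sets, they too assumed the Projection Games Conjecture.

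\subsection{Projection games and their connection to \setc}

The reductions above share one outline. They start from a projection game (a label cover instance) and create one cover-set for each label of each player. A satisfying assignment gives a cover with one set per player. A cover that is $r$ times larger gives each player a list of about $r$ labels. To analyze it, one picks a random label from each list and loses a factor $r^2$ in the value of the game. The game therefore needs soundness error about $1/r^2$, where $r=\Theta(\log n)$ in the main range of interest.

For a tight time bound, the game must also have size $N^{1+o(1)}$, where $N$ is the size of the \tsat\ formula. For $m$ to be polynomial, its labels must have $O(\log N)$ bits. The Projection Games Conjecture~\cite{moshkovitz} asserts that error $\delta$ can be achieved with almost linear size and labels of $O(\log(1/\delta))$ bits, which would meet all three requirements. Each known construction misses one of them. Moshkovitz and Raz~\cite{MR}, and then Dinur and Harsha~\cite{DH}, achieve the size and the error, but with labels of $\poly(1/\delta)$ bits. Parallel repetition~\cite{DS} shortens the labels but raises the size to a power. The quasi-linear constructions from high-dimensional expanders~\cite{BMVY,DOV} are for constant error.

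\subsection{Our Results}

We show that \setc\ does not need the conjecture. Our only assumption is the Satisfiability Hypothesis (SH) of Stearns and Hunt~\cite{SH}: for no constant $c<1$ can \tsat\ on $N$ clauses be decided in deterministic time $O(2^{N^c})$. It is implied by ETH, and unlike ETH it would survive an algorithm with running time $2^{N/\log N}$.

\begin{theorem}\label{thm:gamma}
Assume SH and let $0<\eps<\gamma<1$. No algorithm approximates \setc\ within $(1-\gamma)\ln n$ in time $2^{n^{\gamma-\eps}}\poly(n)$, even on instances with $m\le n^{\gamma}$.
\end{theorem}

Both exponents are the best possible, the first by~\cite{CKW} and the second because exhaustive search takes time $2^m\poly(n)$. The lower bound extends down the curve to running times not far above quasi-polynomial. Call a function $d:\mathbb N\to\mathbb N$ \emph{admissible} if it is nondecreasing, computable in time $\poly(n)$, and satisfies $d(n+1)\le 2d(n)$.

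\begin{theorem}\label{thm:curve}
Assume SH. There is an absolute constant $C$ with the following property. Let $\eps>0$, and let $d=d(n)\ge\exp((\ln\ln n)^C)$ be admissible. Then no algorithm approximates \setc\ within
\[
\ln n-(1+\eps)\ln d
\]
in time $2^{d}\poly(n)$, even on instances with $m\le n$. The same holds for \domset\ on graphs with $n$ vertices.
\end{theorem}

In this range $m^{O(d)}\le 2^{d^{1+o(1)}}$, so the algorithms of both~\cite{CKW} and~\cite{CFG} are optimal up to an additive $o(\ln d)$ in the ratio. Our lower bounds hold already for estimating $\OPT$. Hence no relaxation that can be solved in time $m^{O(d)}$, from any hierarchy, improves on the level-$d$ Lov\'asz--Schrijver relaxation of~\cite{CFG} by more than this amount.

Both theorems follow from one reduction, which uses no assumption. Here and below, $o(1)$ terms tend to zero with $N$, uniformly in the other parameters.

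\begin{theorem}\label{thm:reduction}
There is a constant $0<\beta\le 1/8$ with the following property. Given a 3-CNF formula $\varphi$ with $N$ clauses and an integer $1\le r\le 2^{\log^\beta N}$, one can compute in deterministic time $2^{N^{o(1)}}$ an integer $k$ and a \setc\ instance with
\[
n\le N^{1+o(1)}e^{r}\qquad\text{and}\qquad m\le N^{1+o(1)}\exp\!\big(O(r\log^7 r/\log N)\big),
\]
such that $\OPT\le k$ if $\varphi$ is satisfiable, and $\OPT>rk$ otherwise.
\end{theorem}

In particular $m\le N^{1+o(1)}e^{o(r)}$, and $m\le N^{1+o(1)}$ when $r=O(\log N)$.

The idea is to separate two quantities that the usual analysis ties together, namely the length of the lists and the soundness error. We use games in which no label is consistent with more than an $\eta$ fraction of its neighbors, even when each neighbor holds a list of $\poly(r)$ values. The error $\eta$ may be much larger than $1/r$. The usual reduction fails for such games, because about $1/\eta$ labels per player may be enough to cover everything. However, on average only $\eta r$ of a player's $r$ labels can take part in this kind of cheating at a given place. These labels are few enough to be named in the description of an item and refuted one by one. We call these extra entries \emph{exceptions}. Since the labels of our games have only $\eta^{-1}\poly(\log r)$ bits, a large $\eta$ gives few cover-sets.

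The reduction with exceptions, and the observation that this weak form of soundness suffices, are the new parts of the proof. Without exceptions, our gadget is a version of Feige's partition system~\cite{feige}, applied to projection games as in~\cite{moshkovitz}. The games are built by the composition method of Dinur and Harsha~\cite{DH}, with a standard Reed--Muller inner verifier. The difference is that each composed player consults far fewer outer tests than their analysis would require. Soundness against lists has been studied in other forms, for example in~\cite{moshkovitz,BK,GRS}.

Section~\ref{sec:prelim} defines our games and lists the known results we use. Section~\ref{sec:two} derives the three theorems from two lemmas, which are proved in Sections~\ref{sec:cover} and~\ref{sec:game}. Section~\ref{sec:conclusion} discusses what remains open.

\section{Preliminaries on Projection Games and PCPs}\label{sec:prelim}

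\begin{definition}[Projection games]
A \emph{projection game} is a bipartite multigraph between \emph{players} and \emph{centers}, with no isolated vertices, in which all players have the same degree. Each player $P$ has a set $\Sigma_P$ of \emph{labels}, and the centers share a set $\Sigma$ of \emph{values}. An edge $e$ joins a player $P(e)$ to a center $c(e)$ and carries a map $\pi_e:\Sigma_{P(e)}\to\Sigma$. The game is \emph{satisfiable} if there are labels $a_P$ and values $v_c$ with $\pi_e(a_{P(e)})=v_{c(e)}$ for every edge $e$.
\end{definition}

We write $E_P$ and $E_c$ for the sets of edges at a player $P$ and at a center $c$. Given a list $F_c\subseteq\Sigma$ for every center, the \emph{agreement} of a label $a\in\Sigma_P$ with the lists is
\[
\agr_F(P,a)=\Pr_{e\in E_P}\big[\pi_e(a)\in F_{c(e)}\big].
\]

\begin{definition}[List soundness]\label{def:listsound}
A projection game is \emph{$(\ell,\eta)$-list-sound} if the following holds for all lists $F_c$ of size at most $\ell$. For all but a $1/\ell$ fraction of the players $P$, every label $a\in\Sigma_P$ has $\agr_F(P,a)\le\eta$.
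\end{definition}

Our starting point is the PCP of Moshkovitz and Raz, in the robust form given by Dinur and Harsha. A proof assigns to each \emph{position} a \emph{symbol}, which is a bit string of a fixed length. A \emph{window} is a sequence of $q$ positions together with a Boolean circuit. The circuit accepts or rejects each \emph{view}, that is, each sequence of $q$ symbols.

\begin{theorem}[\cite{MR} and {\cite[Section 6]{DH}}]\label{thm:outer}
There is a constant $\beta_0>0$ with the following property. Given a 3-CNF formula $\varphi$ with $N$ clauses and $2^{-\log^{\beta_0}N}\le\delta\le 1/2$, one can compute in polynomial time a sequence of $N^{1+o(1)}$ windows, whose circuits have size $\delta^{-O(1)}$ (inputs included), such that:
\begin{enumerate}[(i)]
\item If $\varphi$ is satisfiable, then there is a proof whose view is accepted in every window.
\item If $\varphi$ is unsatisfiable, then for every proof, the largest fraction of the $q$ symbols on which the proof agrees with an accepted view is at most $\delta$, on average over the windows.
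\end{enumerate}
\end{theorem}

The circuit size is the parameter called decision complexity in~\cite{DH}. It is tracked through their composition steps, since each step runs an inner verifier on these circuits. We also need expanders on any number of vertices. The next fact follows by adding loops to a constant-degree expander, taking a power, and applying the expander mixing lemma (see~\cite{HLW}).

\begin{fact}\label{fact:expander}
For every $0<\delta\le1/2$ there is a power of two $T$ with $1/\delta\le T\le\delta^{-O(1)}$ such that, on any number of vertices, one can efficiently construct a $T$-regular undirected multigraph with the following property. For all vertex sets $A,A'$ of densities $p,p'$, a random walk of length two from a uniform vertex starts in $A$ and ends in $A'$ with probability at most $pp'+\delta\sqrt{pp'}$.
\end{fact}

Finally, we use the low-degree test of Arora and Sudan. Unless a variable is named, degree means total degree.

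\begin{theorem}[Arora and Sudan~\cite{AS}]\label{thm:AS}
There is a constant $\kappa_0$ with the following property. Let $0<\alpha\le1/2$, let $\F$ be a field with $|\F|\ge(D\mu/\alpha)^{\kappa_0}$, and let $g:\F^\mu\to\F$. Suppose that the best agreement of $g$ on a line with a univariate polynomial of degree at most $D$ is at least $\alpha$, on average over the lines. Then $g$ agrees with a polynomial of degree at most $D$ on at least an $\alpha^{\kappa_0}$ fraction of $\F^\mu$.
\end{theorem}

The following list form is standard, and we derive it in Appendix~\ref{sec:ldt}.

\begin{lemma}\label{lem:lines}
There is an integer constant $\kappa_1$ with the following property. Let $0<\eps\le1/2$ and $|\F|\ge(D\mu/\eps)^{\kappa_1}$. For every $g:\F^\mu\to\F$ there is a set $\cQ$ of at most $\eps^{-\kappa_1}$ polynomials of degree at most $D$ such that the following holds with probability at least $1-\eps$ over uniform $p,h\in\F^\mu$. Every univariate polynomial of degree at most $D$ that agrees with $s\mapsto g(p+sh)$ on at least an $\eps$ fraction of $\F$ equals $s\mapsto Q(p+sh)$ for some $Q\in\cQ$.
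\end{lemma}

\section{Two Ingredients for Proving Theorem~\ref{thm:reduction}}\label{sec:two}

The first ingredient turns a list-sound game into a \setc\ instance. If some item lies in no cover-set, we put $\OPT=\infty$.

\begin{lemma}[From games to covers]\label{lem:cover}
Let $r\ge 9$ be an integer and let $0<\eta\le1/4$. Consider a projection game with $k$ players and $k'$ centers, and let $\Delta$ be an integer which is at least $r$, at least $|\Sigma|$, and at least the maximum degree. In time $2^{O(\Delta^2)}$ times a polynomial in the size of the game, one can construct a \setc\ instance with
\[
m=\sum_P|\Sigma_P|\qquad\text{and}\qquad n\le k'\,\Delta^{O(1)}\exp\big(r+24\,\eta r\ln\Delta\big),
\]
such that $\OPT\le k$ if the game is satisfiable, and $\OPT>rk$ if it is $(r^5,\eta)$-list-sound.
\end{lemma}

The second ingredient supplies the games. Note that the degrees do not depend on the parameter $K$, and that the length of the labels is only polylogarithmic in the list size $\ell$.

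\begin{lemma}[List-sound games of almost linear size]\label{lem:game}
There are constants $\beta_1>0$ and $\ell_0$ with the following property. Given a 3-CNF formula $\varphi$ with $N$ clauses and integers $\ell_0\le\ell\le2^{\log^{\beta_1}N}$ and $2\le K\le\ell$, one can construct in time $\poly(N)\,2^{O(K\log^4\ell)}$ a projection game such that:
\begin{enumerate}[(i)]
\item There are at most $N^{1+o(1)}$ players and centers. The maximum degree and $|\Sigma|$ are at most $2^{O(\log^2\ell)}$, and each player has at most $2^{O(K\log^4\ell)}$ labels.
\item If $\varphi$ is satisfiable, then the game is satisfiable.
\item If $\varphi$ is unsatisfiable, then the game is $(\ell,2/K)$-list-sound.
\end{enumerate}
\end{lemma}

Given these lemmas, the theorems follow by choosing parameters. Throughout, $N$ is sufficiently large.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\beta=\min\{\beta_1/2,1/8\}$. We may assume that $r\ge\sqrt{\log N}$, since raising $r$ to this value changes the claimed bounds only by a factor $N^{o(1)}$. Apply Lemma~\ref{lem:game} with
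\[
\ell=r^5\qquad\text{and}\qquad K=\max\big\{8,\lceil r\log^3r/\log N\rceil\big\},
\]
and then apply Lemma~\ref{lem:cover} with $\eta=2/K$ and $\Delta=2^{O(\log^2r)}=N^{o(1)}$. We have
\[
\eta r\ln\Delta=O\!\left(\frac{\log N}{\log^3r}\cdot\log^2r\right)=o(\log N),
\]
so $n\le N^{1+o(1)}e^r$. The logarithm of the number of labels of a player is
\[
O(K\log^4r)=O(r\log^7r/\log N)+o(\log N),
\]
which gives the bound on $m$. Both steps take time $2^{N^{o(1)}}$. If some item lies in no cover-set, then $\varphi$ is unsatisfiable, and we instead output an instance consisting of $rk+1\le N^{1+o(1)}$ singletons.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gamma}]
Given $\varphi$, let $n=\lceil N^{(1+\eps)/\gamma}\rceil$ and $r=\lceil(1-\gamma)\ln n\rceil$. Theorem~\ref{thm:reduction} gives an instance with at most $N^{1+o(1)}n^{1-\gamma}\le n$ items and at most $N^{1+o(1)}\le n^\gamma$ cover-sets. Duplicate items until there are exactly $n$. A $(1-\gamma)\ln n$-approximation then decides $\varphi$. Since $(1+\eps)(1-\eps/\gamma)\le1-\eps^2$, the total time would be $2^{O(N^{1-\eps^2})}$, contradicting SH.
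\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Let $C=2/\beta$, and suppose that such an algorithm exists. In particular its ratio is at least $1$. Given $\varphi$, let $n$ be the least integer with $d(n)\ge N^{1/(1+\eps/2)}$, and write $d=d(n)$. By admissibility, $d\le2N^{1/(1+\eps/2)}$. Also $\ln\ln n\le(\ln N)^{\beta/2}$. Thus $n=2^{N^{o(1)}}$, and
\[
r=\lceil\ln n-(1+\eps)\ln d\rceil
\]
lies in the range allowed by Theorem~\ref{thm:reduction}. The resulting numbers of items and of cover-sets are both at most
\[
N^{1+o(1)}e^r\le N^{1+o(1)}\,n/d^{1+\eps}\le n/2 .
\]
Duplicate items until there are exactly $n$ and run the algorithm. This decides $\varphi$ in time $2^{d+N^{o(1)}}$, contradicting SH.

For \domset, duplicate items until the items and cover-sets together number $n$. Form a graph in which the cover-sets are a clique and each item is adjacent to the cover-sets containing it. An item in a dominating set can be replaced by any of its neighbors, so the minimum size of a dominating set is $\OPT$.
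\end{proof}

\section{A Reduction with Exceptions}\label{sec:cover}

In this section we prove Lemma~\ref{lem:cover}. It helps to think of an item as a rule which, given any satisfying assignment, names a player responsible for covering it. In Feige's gadget the rule looks at the value of one center $c$ and applies a function $\xi:\Sigma\to E_c$. Our rule first checks a short list of exceptions of the form ``if the center of edge $e$ has value $v$, then $P(e)$ is responsible.'' It falls back on $\xi$ only if none of them applies.

\subsection{The construction}

Put
\[
R=r+2+24\,\eta r\ln\Delta .
\]
An \emph{exception for $c$} is a pair $(e,v)$, where $v\in\Sigma$ and $e$ is an edge whose center has a common neighbor with $c$. There are at most $\Delta^3|\Sigma|\le\Delta^4$ exceptions for $c$. A label $a$ of a player $P$ \emph{triggers} $(e,v)$ if there is an edge $e'\in E_P$ with $c(e')=c(e)$ and $\pi_{e'}(a)=v$.

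A \emph{box} at $c$ is a set of functions of the form $\prod_{v\in\Sigma}A_v\subseteq E_c^{\Sigma}$. Its \emph{density} is $\prod_v(|A_v|/|E_c|)$. For each integer $j\ge0$ with $x_j:=R-4j\ln\Delta\ge0$, we construct a family $\Xi_{c,j}\subseteq E_c^\Sigma$ that meets every box of density at least $e^{-x_j}$. There are at most $2^{\Delta^2}$ boxes, and by averaging some function lies in an $e^{-x_j}$ fraction of the dense boxes that are not yet met. Choosing such functions greedily gives
\begin{equation}\label{eq:family}
|\Xi_{c,j}|\le\lceil\Delta^2e^{x_j}\rceil\le2\Delta^2e^{R}\Delta^{-4j}.
\end{equation}

The items are the triples $(c,W,\xi)$, where $c$ is a center, $W$ is a set of exceptions for $c$ with $x_{|W|}\ge0$, and $\xi\in\Xi_{c,|W|}$. There is a cover-set $S_{P,a}$ for every player $P$ and label $a\in\Sigma_P$. It contains the item $(c,W,\xi)$ if at least one of the following holds.
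\begin{enumerate}[(C1)]
\item There is $(e,v)\in W$ with $P(e)=P$ and $\pi_e(a)=v$.
\item There is $e\in E_c$ with $P(e)=P$ and $\xi(\pi_e(a))=e$, and $a$ triggers no member of $W$.
\end{enumerate}

There are at most $\Delta^{4j}$ sets $W$ of size $j$. By~\eqref{eq:family} we get $n\le k'\cdot(R+1)\cdot2\Delta^2e^R$, which is the claimed bound because $R=O(\Delta\ln\Delta)$. The same estimate shows that $e^R\le 2^{O(\Delta^2)}$, and so the running time is as claimed.\footnote{If randomness is allowed, the greedy search can be replaced by sampling $\lceil 2\Delta^2e^{x_j}\rceil$ functions, with one family shared by all centers of the same degree. For $r=O(\log N)$, this makes Theorem~\ref{thm:reduction} a randomized polynomial-time reduction.}

Suppose that labels $a_P$ and values $v_c$ satisfy the game. We claim that the $k$ sets $S_{P,a_P}$ cover every item $(c,W,\xi)$. If some $(e,v)\in W$ has $v=v_{c(e)}$, then the set of the player $P(e)$ contains the item by (C1). Otherwise no label $a_P$ triggers a member of $W$. In that case let $e=\xi(v_c)$. The set of the player $P(e)$ contains the item by (C2).

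\subsection{Proof of soundness}

Suppose that the game is $(r^5,\eta)$-list-sound, and consider any collection of at most $rk$ cover-sets. Let $L_P$ be the set of labels $a$ for which $S_{P,a}$ is in the collection. We will find an uncovered item.

A random center will mean $c(e)$ for a uniform edge $e$. Note that $P(e)$ is then a uniform player, and that given $c(e)=c$, the edge $e$ is uniform in $E_c$. For a center $c$ and a value $v$, define the \emph{load} and the \emph{frequency}
\[
\lambda_c=\E_{e\in E_c}|L_{P(e)}|,\qquad p_c(v)=\Pr_{e\in E_c}\big[v\in\pi_e(L_{P(e)})\big].
\]
Then $\E_c\lambda_c\le r$ and $\sum_vp_c(v)\le\lambda_c$. Call $c$ \emph{heavy} if $\lambda_c>r^4$, and \emph{light} otherwise. A random center is heavy with probability at most $r^{-3}$. Define the lists of popular values by
\[
F_c=\{v: p_c(v)\ge1/r\}\ \text{ if $c$ is light},\qquad F_c=\emptyset\ \text{ if $c$ is heavy}.
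\]
Each list has size at most $r^5$.

Call a player $P$ \emph{good} if every label $a\in\Sigma_P$ has $\agr_F(P,a)\le\eta$ and fewer than half of the edges of $P$ lead to heavy centers. Call it \emph{bad} otherwise. By list soundness and Markov's inequality, the fraction of bad players is at most $r^{-5}+2r^{-3}\le3r^{-3}$. The next claim says that any single label of a good player can be refuted by one exception.

\begin{claim}\label{cla:refute}
Every label $a$ of a good player $P$ triggers a pair $(e,v)$ with $v\notin\pi_e(L_{P(e)})$. This pair is an exception for every center adjacent to $P$.
\end{claim}
\begin{proof}
Since $\eta+1/2<1$, some edge $e'\in E_P$ leads to a light center $c'$ and has $v:=\pi_{e'}(a)\notin F_{c'}$. Then $p_{c'}(v)<1$, so $v\notin\pi_e(L_{P(e)})$ for some $e\in E_{c'}$. The second statement holds because $P$ is adjacent to $c'$.
\end{proof}

Next we show that there are few labels to refute. Let $q_c(v)$ be the average, over $e\in E_c$, of the number of labels $a\in L_{P(e)}$ with $\pi_e(a)=v$, where edges of bad players contribute $0$. Let $y_c=\sum_{v\in F_c}q_c(v)$. Averaging over players instead of centers gives
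\begin{equation}\label{eq:popular}
\E_c\,y_c=\E_P\Big[\mathbf 1[P\text{ is good}]\sum_{a\in L_P}\agr_F(P,a)\Big]\le\eta r .
\end{equation}
Call a center \emph{usable} if it is light and at most a $1/(2r)$ fraction of its edges come from bad players. Define
\[
\cost(c)=(1+1/r)\,\lambda_c+12\,y_c\ln\Delta .
\]

\begin{claim}\label{cla:center}
Some usable center $c$ has $\cost(c)\le R$.
\end{claim}
\begin{proof}
A random center fails to be usable with probability at most $r^{-3}+2r\cdot3r^{-3}\le7r^{-2}$. The cost is nonnegative, and by~\eqref{eq:popular} its expectation is at most $r+1+12\eta r\ln\Delta$. Hence some usable center has cost at most
\[
\frac{r+1+12\eta r\ln\Delta}{1-7r^{-2}}\le(1+8r^{-2})(r+1+12\eta r\ln\Delta)\le R,
\]
where we used $r\ge9$.
\end{proof}

Fix such a center $c$. Because it is usable, every $v\in F_c$ satisfies
\begin{equation}\label{eq:goodshare}
q_c(v)\ge p_c(v)-1/(2r)\ge p_c(v)/2 .
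\end{equation}
We now define a box $\prod_vA_v$ and a set $W$ of exceptions for $c$.
\begin{itemize}
\item If $p_c(v)\le1/2$, let $A_v=\{e\in E_c: v\notin\pi_e(L_{P(e)})\}$.
\item If $p_c(v)>1/2$, choose an edge $e_v\in E_c$ of a good player such that at most $2q_c(v)$ labels $a\in L_{P(e_v)}$ have $\pi_{e_v}(a)=v$. Such an edge exists since at least half of the edges of $c$ come from good players. Let $A_v=\{e_v\}$. For each of these labels, add to $W$ the exception given by Claim~\ref{cla:refute}.
\end{itemize}
Values of the second kind lie in $F_c$, so $|W|\le2y_c$.

To estimate the density of the box, we bound $\ln(|E_c|/|A_v|)$ for each $v$, using $-\ln(1-p)\le p+p^2$ for $0\le p\le1/2$.
\begin{itemize}
\item If $v\notin F_c$, then $p_c(v)<1/r$, and the bound is $(1+1/r)\,p_c(v)$.
\item If $v\in F_c$ and $p_c(v)\le1/2$, the bound is $2p_c(v)$, which is at most $4q_c(v)$ by~\eqref{eq:goodshare}.
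\item If $p_c(v)>1/2$, the bound is $\ln\Delta$, which is at most $4q_c(v)\ln\Delta$ by~\eqref{eq:goodshare}.
\end{itemize}
Summing over $v$, the box has density $e^{-x}$ with
\[
x\le(1+1/r)\lambda_c+4y_c\ln\Delta=\cost(c)-8y_c\ln\Delta\le R-4|W|\ln\Delta=x_{|W|}.
\]
In particular $x_{|W|}\ge0$, and the box contains a function $\xi\in\Xi_{c,|W|}$.

We claim that the item $(c,W,\xi)$ is uncovered. Let $a\in L_P$. Condition (C1) fails for $S_{P,a}$, because every $(e,v)\in W$ has $v\notin\pi_e(L_{P(e)})$. For (C2), suppose that $e\in E_c$ has $P(e)=P$ and $\xi(v)=e$, where $v=\pi_e(a)$. Then $e\in A_v$ although $v\in\pi_e(L_{P(e)})$. This is possible only if $p_c(v)>1/2$ and $e=e_v$. But then $W$ contains an exception that $a$ triggers, so (C2) fails too. This proves Lemma~\ref{lem:cover}.\qed

\section{A List-Sound Game of Almost Linear Size}\label{sec:game}

In this section we prove Lemma~\ref{lem:game}. Each window of Theorem~\ref{thm:outer} will be encoded by a low-degree polynomial, and the centers will hold the values of these polynomials. A player picks a position of the proof and $K$ windows that contain it. Its label describes a small piece of each of the $K$ encodings, and the pieces must agree on a fingerprint of the symbol at the common position. A label can always follow one window and ignore the others, which accounts for an agreement of about $1/K$. We will show that it can rarely follow two windows, even with the help of lists.

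We take $\beta_1=\min\{\beta_0/2,1/4\}$, let $\ell_0$ be a sufficiently large constant, and set
\[
\alpha=\ell^{-4},\qquad J_0=\alpha^{-2\kappa_1},\qquad J=\ell J_0,\qquad \delta=\frac1{6\ell^3J^2}.
\]
Since $\delta=\ell^{-O(1)}$, we may apply Theorem~\ref{thm:outer} to $\varphi$ with this $\delta$. The circuits of the resulting windows have size $\ell^{O(1)}$.

\subsection{Encoding one window}

Introduce a variable for each gate in the circuit of a window $u$. This gives a 3-CNF formula $\Psi_u$ such that a view is accepted if and only if it extends to a satisfying assignment of $\Psi_u$. For a suitable $M=O(\log\ell)$, we name its variables $x(y)$ with $y\in\{0,1\}^{2M}$, as follows. Identify each $i\in[q]$ with a distinct string in $\{0,1\}^M$. The bits of the $i$-th symbol of the view are placed among the variables $x(i,\cdot)$, in the same way for all $u$ and $i$. The other variables $x(i,\cdot)$ are padding and occur in no clause.

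Let $\mu=6M+3$, $D=3\mu$, and $\nu=\mu+4$. Let $\F$ be a prime field with $\ell^{\kappa_2}\le|\F|\le2\ell^{\kappa_2}$, where $\kappa_2$ is a sufficiently large constant. None of the parameters above depends on $\kappa_2$. We can therefore assume that Lemma~\ref{lem:lines} applies with $\eps=\alpha^2$, degree $D$, and dimension $\mu+1$, and that
\begin{equation}\label{eq:field}
|\F|>\frac{4D\nu J_0}{\alpha^2}\qquad\text{and}\qquad|\F|>3\ell^3J^2D .
\end{equation}

Write a point $w\in\F^\mu$ as $(y_1,y_2,y_3,\zeta_1,\zeta_2,\zeta_3)$ with $y_j\in\F^{2M}$ and $\zeta_j\in\F$. Let $\chi_u$ be the multilinear polynomial whose value at a Boolean point $w$ is $1$ if $\Psi_u$ contains the clause $\bigvee_{j=1}^3(x(y_j)=\zeta_j)$, and $0$ otherwise. For a polynomial $Q$ on $\F^{\mu+1}$, define
\[
Q_0(y)=Q(0,y,0,\dots,0)\quad(y\in\F^{2M}),\qquad Q_j(w)=Q(j,w)\quad(1\le j\le\mu).
\]
We say that $Q$ is \emph{correct for $u$} if it has degree at most $D$ and satisfies the polynomial identity
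\begin{equation}\label{eq:identity}
\chi_u(w)\prod_{j=1}^3\big(Q_0(y_j)-\zeta_j\big)=\sum_{j=1}^{\mu}(w_j^2-w_j)\,Q_j(w).
\end{equation}
For any $Q$ of degree at most $D$, both sides have degree at most $4D$.

\begin{claim}\label{cla:correct}
\begin{enumerate}[(i)]
\item For every accepted view of $u$ there is a correct $Q$ such that, for each $i\in[q]$, the polynomial $Q_0(i,\cdot)$ is the multilinear extension of the $i$-th symbol padded with zeros.
\item Every correct $Q$ determines an accepted view of $u$. Its $i$-th symbol is a function of the polynomial $Q_0(i,\cdot)$, and this function does not depend on $u$ or $i$.
\end{enumerate}
\end{claim}
\begin{proof}
For (i), extend the view to a satisfying assignment with zero padding, and let $Q_0$ be its multilinear extension. The left side of~\eqref{eq:identity} has degree at most $2\mu$ and vanishes on $\{0,1\}^\mu$. Dividing it successively by the polynomials $w_j^2-w_j$ leaves a multilinear remainder, which must be zero. The quotients $Q_j$ have degree at most $2\mu$. Interpolating $Q_0,\dots,Q_\mu$ in the first coordinate gives $Q$ of degree at most $3\mu$.

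For (ii), set $x(y)=1$ if $Q_0(y)=1$, and $x(y)=0$ otherwise. The right side of~\eqref{eq:identity} vanishes at Boolean points. So every clause has an index $j$ with $Q_0(y_j)=\zeta_j$, and hence $x(y_j)=\zeta_j$. Thus $x$ satisfies $\Psi_u$, and we read off the view from $x$.
\end{proof}

A \emph{seed} is a tuple $\omega=(w,z,p,h)$ in $\Omega=\F^\mu\times\F^M\times\F^{\mu+1}\times\F^{\mu+1}$. Fix a seed and an index $i\in[q]$. Let $p_1,\dots,p_{\nu-1}$ be the $\mu+3$ points at which $Q$ is evaluated when we check~\eqref{eq:identity} at $w$. Let $p_\nu=(0,i,z,0,\dots,0)$, so that $Q(p_\nu)=Q_0(i,z)$. Let $\sigma$ be the curve of degree at most $\nu$ with $\sigma(0)=p$ and $\sigma(j)=p_j$ for $1\le j\le\nu$. Define the surface
\[
\Gamma_{i,\omega}(t,s)=\sigma(t)+sh .
\]
A \emph{table} for $(u,i,\omega)$ is a polynomial $G(t,s)$, of degree at most $D\nu$ in $t$ and at most $D$ in $s$, such that~\eqref{eq:identity} holds at $w$ when $G(j,0)$ is substituted for $Q(p_j)$ for each $1\le j<\nu$. Its \emph{fingerprint} is $G(\nu,0)$. If $Q$ is correct for $u$, then $Q\circ\Gamma_{i,\omega}$ is a table with fingerprint $Q_0(i,z)$. The next lemma is a converse.

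\begin{lemma}\label{lem:decode}
For every window $u$ and every $g:\F^{\mu+1}\to\F$, there is a set of at most $J_0$ polynomials, all correct for $u$, with the following property. For each $i\in[q]$, with probability at least $1-3\alpha$ over $\omega$, every table for $(u,i,\omega)$ that agrees with $g\circ\Gamma_{i,\omega}$ on at least a $3\alpha$ fraction of $\F^2$ equals $Q\circ\Gamma_{i,\omega}$ for some $Q$ in the set.
\end{lemma}
\begin{proof}
Let $\cQ$ be the set given by Lemma~\ref{lem:lines} for $g$ and $\eps=\alpha^2$, so that $|\cQ|\le J_0$. We show that its correct members have the required property. Write $\Gamma=\Gamma_{i,\omega}$. Call $t\in\F$ \emph{faulty} if the conclusion of Lemma~\ref{lem:lines} fails for the pair $(\sigma(t),h)$.

For $t\notin\{1,\dots,\nu\}$, the point $p$ has a nonzero coefficient in $\sigma(t)$, so the pair $(\sigma(t),h)$ is uniform. The expected fraction of faulty $t$ is therefore at most $\alpha^2+\nu/|\F|\le2\alpha^2$. By Markov's inequality, this fraction exceeds $\alpha$ with probability at most $2\alpha$. By the Schwartz--Zippel lemma and~\eqref{eq:field}, the probability that some incorrect $Q\in\cQ$ satisfies~\eqref{eq:identity} at $w$ is at most $4DJ_0/|\F|\le\alpha$. Suppose that neither event occurs.

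Let $G$ be a table with agreement at least $3\alpha$. For at least a $2\alpha$ fraction of all $t$, the polynomial $G(t,\cdot)$ agrees with $g\circ\Gamma(t,\cdot)$ on at least an $\alpha^2$ fraction of $\F$. At least $\alpha|\F|$ of these $t$ are not faulty, and for each of them $G(t,\cdot)=Q\circ\Gamma(t,\cdot)$ for some $Q\in\cQ$. A single $Q$ serves at least $\alpha|\F|/J_0>D\nu$ values of $t$. Both $G$ and $Q\circ\Gamma$ have degree at most $D\nu$ in $t$, so they are equal. Since $G$ is a table, $Q$ satisfies~\eqref{eq:identity} at $w$, and so $Q$ is correct.
\end{proof}

\subsection{The game}

A \emph{slot} is a pair $(u,i)$ of a window and an index $i\in[q]$. It \emph{points to} the $i$-th position of $u$. For each position, place the graph of Fact~\ref{fact:expander}, with parameter $\delta$, on the slots that point to it. Index the $T$ neighbors of each slot by the elements of the field $\F_T$. Since $T\ge 1/\delta\ge K$, we can fix distinct $\theta_1,\dots,\theta_K\in\F_T$.

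\begin{itemize}
\item The \emph{centers} are the pairs $(u,p')$ of a window and a point $p'\in\F^{\mu+1}$, and $\Sigma=\F$. We discard the centers that receive no edge.
\item A \emph{player} consists of a slot, two elements $f,f'\in\F_T$, and a seed $\omega$. For $j\in[K]$, let $(u_j,i_j)$ be the neighbor of the slot with index $f+\theta_jf'$, and let $\Gamma_j=\Gamma_{i_j,\omega}$.
\item A \emph{label} of this player is a tuple $(G_1,\dots,G_K)$, where $G_j$ is a table for $(u_j,i_j,\omega)$ and all $K$ tables have the same fingerprint.
\item For each $j\in[K]$ and $(t,s)\in\F^2$, the player has an \emph{edge} to the center $(u_j,\Gamma_j(t,s))$. This edge maps the label to $G_j(t,s)$.
\end{itemize}

For a uniform player, each slot $(u_j,i_j)$ is uniform, all $K$ slots point to the same position, and $\omega$ is independent of them. For $j\ne j'$, the two indices $f+\theta_jf'$ and $f+\theta_{j'}f'$ are independent and uniform. Hence $(u_j,i_j)$ and $(u_{j'},i_{j'})$ are distributed as the ends of a random walk of length two.

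We check part (i) of Lemma~\ref{lem:game}. The quantities $q$, $T$, and $|\F|$ are $\ell^{O(1)}$, and both $|\Omega|$ and $|\F|^{\mu+1}$ are $2^{O(\log^2\ell)}=N^{o(1)}$. So there are at most $N^{1+o(1)}$ players and centers. Each player has degree $K|\F|^2$. Each slot is the $j$-th slot of exactly $T^2|\Omega|$ players, so the centers of one window have $qKT^2|\Omega||\F|^2=2^{O(\log^2\ell)}$ edges in total. A table has $(D\nu+1)(D+1)=O(\log^3\ell)$ coefficients, so a label has $O(K\log^4\ell)$ bits. Enumerating all labels gives the stated running time.

For part (ii), take a proof that is accepted in every window, and encode the view of each window $u$ by a polynomial $Q^u$ as in Claim~\ref{cla:correct}(i). Give the center $(u,p')$ the value $Q^u(p')$, and give each player the tables $G_j=Q^{u_j}\circ\Gamma_j$. Every fingerprint is the value at $z$ of the multilinear extension of the same padded symbol. The tables therefore form a label, and all edges are satisfied.

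\subsection{Proof of list soundness}

Suppose that $\varphi$ is unsatisfiable, and fix lists $F_c$ of size at most $\ell$. For each window $u$, choose functions $g_{u,1},\dots,g_{u,\ell}:\F^{\mu+1}\to\F$ such that every center $(u,p')$ satisfies
\[
F_{(u,p')}\subseteq\{g_{u,1}(p'),\dots,g_{u,\ell}(p')\}.
\]
Let $\cQ_u$ be the union of the $\ell$ sets that Lemma~\ref{lem:decode} gives for these functions. It consists of at most $J$ polynomials, and each of them determines an accepted view of $u$ by Claim~\ref{cla:correct}(ii).

For a uniform player, consider the following three events.
\begin{enumerate}[(B1)]
\item For some $j\in[K]$ and one of the $\ell$ functions chosen for $u_j$, the conclusion of Lemma~\ref{lem:decode} fails for $(u_j,i_j,\omega)$.
\item For some $j\ne j'$, $Q\in\cQ_{u_j}$, and $Q'\in\cQ_{u_{j'}}$, the $i_j$-th symbol of the view of $Q$ equals the $i_{j'}$-th symbol of the view of $Q'$.
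\item For some $j\ne j'$, $Q\in\cQ_{u_j}$, and $Q'\in\cQ_{u_{j'}}$, these two symbols differ but $Q_0(i_j,z)=Q'_0(i_{j'},z)$.
\end{enumerate}

\begin{claim}\label{cla:events}
Each of the three events has probability at most $1/(3\ell)$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:decode}, event (B1) has probability at most $K\ell\cdot3\alpha\le3\ell^{-2}\le1/(3\ell)$.

For (B2), enumerate each set $\cQ_u$, and fix $j\ne j'$ and two indices $a,a'\in[J]$. Let $\tau(u,i)$ be the $i$-th symbol of the view of the $a$-th member of $\cQ_u$, and leave it undefined if there is no such member. Define $\tau'$ from $a'$ in the same way. For a position $b$ and a symbol $v$, let $p_{b,v}$ and $p'_{b,v}$ be the fractions of the slots pointing to $b$ on which $\tau$ and $\tau'$, respectively, equal $v$. Condition on the slots of the player pointing to $b$. By Fact~\ref{fact:expander} and the Cauchy--Schwarz inequality, the probability that $\tau(u_j,i_j)$ and $\tau'(u_{j'},i_{j'})$ are defined and equal is at most
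\[
\sum_v\Big(p_{b,v}\,p'_{b,v}+\delta\sqrt{p_{b,v}\,p'_{b,v}}\Big)\le\max_vp_{b,v}+\delta .
\]
Consider the proof that assigns to each position $b$ a symbol maximizing $p_{b,v}$. It agrees with $\tau$ on a uniform slot with probability $\E_b\max_vp_{b,v}$, where $b$ is the position of that slot. On each window, $\tau$ is either undefined or an accepted view. So this probability is at most $\delta$ by Theorem~\ref{thm:outer}(ii). A union bound over $j,j',a,a'$ shows that (B2) has probability at most $2\delta K^2J^2\le1/(3\ell)$.

For (B3), fix the slots of the player and the polynomials $Q$ and $Q'$. If the two symbols differ, then $Q_0(i_j,\cdot)$ and $Q'_0(i_{j'},\cdot)$ are distinct polynomials, by Claim~\ref{cla:correct}(ii). They agree at the uniform point $z$ with probability at most $D/|\F|$. Hence (B3) has probability at most $K^2J^2D/|\F|$, which is at most $1/(3\ell)$ by~\eqref{eq:field}.
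\end{proof}

Thus all but a $1/\ell$ fraction of the players avoid all three events. Let $P$ be such a player and let $(G_1,\dots,G_K)$ be any of its labels. Call $j$ \emph{close} if $G_j(t,s)\in F_{(u_j,\Gamma_j(t,s))}$ for at least a $3\alpha\ell$ fraction of the pairs $(t,s)$.

If $j$ is close, then $G_j$ has agreement at least $3\alpha$ with $g\circ\Gamma_j$ for one of the $\ell$ functions $g$ chosen for $u_j$. Since (B1) does not occur, $G_j=Q\circ\Gamma_j$ for some $Q\in\cQ_{u_j}$, and its fingerprint is $Q_0(i_j,z)$. All tables in a label have the same fingerprint, so two close indices would cause (B2) or (B3). Hence at most one index is close, and the agreement of the label with the lists is at most
\[
\frac1K+3\alpha\ell\le\frac2K .
\]
This proves part (iii), and with it Lemma~\ref{lem:game}.\qed

\section{Conclusion}\label{sec:conclusion}

Under SH, the simple sub-exponential algorithms of~\cite{CKW,CFG} give the right answer for \setc\ and \domset, up to an additive $o(\ln d)$ in the ratio, for all $d\ge\exp((\ln\ln n)^C)$. For smaller $d$, Theorem~\ref{thm:curve} determines the best ratio only up to an additive $(\ln\ln n)^{O(1)}$. In particular, it does not identify the coefficient of $\ln\ln n$ for polynomial-time algorithms, which under ETH lies between two constants~\cite{slavik,feige,harris}.

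We have not proved the Projection Games Conjecture. Our games have soundness error about $1/K$ with labels of more than $K$ bits, and it is the reduction that makes up the difference. It would be interesting to know whether other results that assume the conjecture can be based on list soundness instead. A related question is whether Lemma~\ref{lem:game} holds with labels of $O(\log\ell)$ bits for constant $K$, and for $\ell$ polynomial in $N$.

\appendix

\section{The List Form of the Low-Degree Test}\label{sec:ldt}

For completeness, we derive Lemma~\ref{lem:lines} from Theorem~\ref{thm:AS}.

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
Let $\rho=(\eps^2/4)^{\kappa_0}$, where we may assume $\kappa_0\ge1$. For a large enough constant $\kappa_1$, Theorem~\ref{thm:AS} applies with $\alpha=\eps^2/4$, and we have
\[
4/\rho\le\eps^{-\kappa_1}\qquad\text{and}\qquad(D+1)/|\F|\le\eps\rho^2/20 .
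\]
Let $\cQ$ be the set of all polynomials of degree at most $D$ that agree with $g$ on at least a $\rho/2$ fraction of $\F^\mu$. Two distinct members agree with each other on at most a $D/|\F|\le\rho^2/20$ fraction. Suppose that $\cQ$ had $t=\lfloor4/\rho\rfloor+1\le6/\rho$ members. By inclusion-exclusion, the union of their agreement sets with $g$ would have density at least $t\rho/2-t^2\rho^2/40>1$. Hence $|\cQ|\le4/\rho$.

Let $Z$ be the set of points where $g$ agrees with some member of $\cQ$. Define $g'(x)=x_1^{D+1}$ on $Z$ and $g'=g$ elsewhere, and let $Q$ be any polynomial of degree at most $D$. Inside $Z$, it agrees with $g'$ on at most $(D+1)|\F|^{\mu-1}$ points. Outside $Z$, it agrees with $g'$ nowhere if $Q\in\cQ$, and on fewer than $(\rho/2)|\F|^\mu$ points otherwise. So its agreement with $g'$ is less than $\rho$. By Theorem~\ref{thm:AS}, the average best agreement of $g'$ on a line is less than $\eps^2/4$.

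Now consider a pair $(p,h)$ with $h\ne0$ for which the conclusion of the lemma fails. There is a univariate polynomial of degree at most $D$ that agrees with $g$ on an $\eps$ fraction of this line and is not the restriction of any member of $\cQ$. At most $|\cQ|D\le\eps|\F|/2$ of its agreement points lie in $Z$, so it agrees with $g'$ on at least an $\eps/2$ fraction of the line. Such pairs therefore have probability less than $\eps/2$. Since $h=0$ has probability at most $\eps/2$, the lemma follows.
\end{proof}

\end{document}
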